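# Sharp asymptotics for critical first-passage percolation on the triangular lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the generating functions of the point-to-line and point-to-point passage times in Bernoulli critical first-passage percolation on the triangular lattice, up to a polynomially small relative error. Every cumulant equals an explicit multiple of $\log n$, plus a constant, plus $O(n^{-c})$. We prove the central limit theorem with explicit centring conjectured by Yao, and obtain precise local large deviations. As a special case, the planar one-arm probability is $Cn^{-5/48}(1+O(n^{-c}))$.

## 1. Introduction

Give the sites of $\mathbb Z+e^{i\pi/3}\mathbb Z$ independent weights $t(v)\in\{0,1\}$, each value having probability $1/2$. View the sites as hexagonal faces, blue for $0$ and yellow for $1$. The passage time of a path is the sum of its weights. Let $T(0,x)$, $b_{0,n}$ and $c_n$ be the passage times from $0$ to the site $x$, to $\{\operatorname{Re}v\ge n\}$, and to the circle of radius $n$. Put
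$$\lambda_1=\frac1{2\sqrt3\pi},\qquad \lambda_2=\frac2{3\sqrt3\pi}-\frac1{2\pi^2}.$$

### Previous results

Yao [Y18] proved that $b_{0,n}\sim\lambda_1\log n$ a.s., that $Eb_{0,n}\sim\lambda_1\log n$, and that $\operatorname{Var}b_{0,n}\sim\lambda_2\log n$. For $T(0,x)$ the constants are doubled and the law of large numbers holds in probability. Damron, Hanson and Lam [DHL] extended these first-order asymptotics to general critical weights.

Kesten and Zhang [KZ] proved a central limit theorem centred at the mean. An error $o(\log n)$ in the mean is too large to allow centring at $\lambda_1\log n$. In [Y19, §1.1], Yao notes that Corollary 1.2 of [Y18] must therefore be weakened, and conjectures the explicit form. He also proves large-deviation lower bounds up to factors $n^{o(1)}$ and asks for matching upper bounds [Y19, Question 2].

The event $c_n=0$ is the one-arm event, which has probability $n^{-5/48+o(1)}$ [LSW02]. Schramm [Sch, Problem 3.1] asked for arm estimates that are sharp up to constants. Du, Gao, Li and Zhuang [DGLZ] obtained them for half-plane and polychromatic arms, and left the planar one-arm case open.

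### New results

The function
$$\Lambda(z)=\frac1{12}-\frac3{4\pi^2}\arccos^2\frac z2$$
is holomorphic off $(-\infty,-2]$. It satisfies $\Lambda(0)=-5/48$ and $\Lambda(1)=0$.

**Theorem 1.** For every $z_0\ge1$ there are a complex neighbourhood $V$ of $[0,z_0]$, a constant $c>0$, and zero-free holomorphic functions $A_1,A_2$ on $V$, positive on $[0,z_0]$, such that uniformly in $z\in V$,
$$E z^{b_{0,n}}=\frac{1+z}2\,A_1(z)\,(2n)^{\Lambda(z)}\big(1+O(n^{-c})\big),$$
$$E z^{T(0,x)}=\Big(\frac{1+z}2\Big)^2A_2(z)\,|x|^{2\Lambda(z)}\big(1+O(|x|^{-c})\big).$$
The first formula also holds for the passage time from $0$ to the boundary of any finite simply connected union of hexagons containing $0$. There $2n$ is replaced by the conformal radius, and the error is uniform in the domain.

**Corollary 2.** Let $(Y,L)$ be $(b_{0,n},\log 2n)$, $(c_n,\log n)$ or $(T(0,x),2\log|x|)$. Write Theorem 1 as $Ez^Y=A(z)e^{\Lambda(z)L}(1+O(e^{-cL}))$.

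1. The $j$-th cumulant of $Y$ is $\lambda_jL+a_j+O(e^{-cL})$, where $\lambda_j=\partial_s^j\Lambda(e^s)|_{s=0}$ and $a_j$ is a constant. In particular,
$$Eb_{0,n}=\lambda_1\log 2n+a_1+O(n^{-c}),\qquad \operatorname{Var}b_{0,n}=\lambda_2\log 2n+a_2+O(n^{-c}).$$
2. The Kolmogorov distance between $(Y-\lambda_1L)/\sqrt{\lambda_2L}$ and $N(0,1)$ is $O(L^{-1/2})$.
3. Fix $K$. Uniformly in integers $1\le k\le KL$,
$$P(Y=k)=\frac{A(r)\,r^{-k}e^{\Lambda(r)L}}{\sqrt{2\pi L\,r(r\Lambda'(r))'}}\big(1+O(1/k)\big),\qquad\text{where } r\Lambda'(r)=k/L .$$
4. For fixed $k\ge0$, $P(Y=k)\sim A(0)e^{-5L/48}(3L/8\pi)^k/k!$. For $k=0$, there are $C_1,C_2>0$ with
$$P(c_n=0)=C_1n^{-5/48}(1+O(n^{-c})),\qquad P(T(0,x)=0)=C_2|x|^{-5/24}(1+O(|x|^{-c})).$$

Part 1 sharpens the moment asymptotics of [Y18]. Part 2 proves Yao's conjecture, part 3 gives the large deviations he asked for in precise form, and part 4 settles the planar one-arm case of Schramm's problem. To my knowledge these results are new. The functions $A_1,A_2$ and the exponent $c$ are not computed.

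### Method and credit

The main estimate is Theorem 4.1. It gives a polynomial rate, uniform over all lattice domains, for the law of the drop in conformal radius caused by one unit of passage time.

Its proof needs Smirnov's theorem [Sm01] with a uniform rate. Polynomial rates for Cardy's formula appear in [MNW, BCL], and for the chordal interface in [BR]. We prove the version we need using the observable of Khristoforov and Smirnov [KhS]. The passage from an observable to Brownian motion follows [LSW04, Sm06]; see [BJK] for a quantitative version. Decomposing at blue circuits goes back to [Kes, KZ]. The coupling in Section 5 is of the kind used in [GPS, Cam], and a similar comparison of scales is used in [DGLZ].

Besides RSW, FKG and classical analysis, we use one result, due to Schramm, Sheffield and Wilson [SSW, Theorem 1 and Proposition 2]. Let $\beta$ be a standard Brownian motion, and let $\Theta\in[0,2\pi]$ be the instantaneously reflected diffusion
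$$\Theta_t=\sqrt6\,\beta_t+\int_0^t\cot(\Theta_s/2)\,ds. \tag{1.1}$$
Near the endpoints it behaves as a Bessel process of dimension $5/3$, so there is no local time term. Its hitting time $S$ of $2\pi$ satisfies
$$Ee^{-\lambda S}=\frac1{\chi(\lambda)},\qquad \chi(\lambda)=2\cos\Big(\pi\sqrt{\tfrac19-\tfrac{4\lambda}3}\Big),\qquad \operatorname{Re}\lambda>-\tfrac5{48}. \tag{1.2}$$
Thus $S$ has a bounded density, unbounded support and an exponential tail. Note that $\chi(\Lambda(z))=z$.

Positive constants $c,C$ may change from line to line. They may depend on $z_0$, but never on the domain. We set $0^0=1$.

## 2. Domains and layers

For sets of faces $U,U'$, let $d(U,U')$ be the least number of yellow faces on a path from $U$ to $U'$, **not counting the two end faces**. It depends only on the colours outside $U\cup U'$. Let $B(x,r)$ be the set of faces with centre within distance $r$ of $x$.

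A *domain* is a connected set $D$ of faces with nonempty connected complement, such that $D$ or $D^c$ is finite. We identify it with a Jordan domain of the sphere, which contains $\infty$ if $D^c$ is finite. A domain carries a marked face $x$.

Let $\varphi_D:\mathbb D\to D$ be conformal, with $\varphi_D(0)=x$ and $\varphi_D'(0)=\operatorname{CR}(D)>0$. *Conformal* distances and boundary *angles* are measured after applying $\varphi_D^{-1}$. Put
$$X(D)=\log\operatorname{CR}(D),\qquad R(D)=\operatorname{dist}(x,\partial D),\qquad \ell(D)=\operatorname{diam}D^c\in(0,\infty].$$
The *mesh* $\delta(D)$ is the largest conformal diameter of a face of $D$.

**Lemma 2.1.**

(a) $\operatorname{CR}\ge R\ge\frac12$, $\ \operatorname{CR}\asymp R+R^2/\ell$, and $\delta\le C\min(R,\ell)^{-1/2}$.

(b) If $x\in D'\subset D$, then $\delta(D')\le C(\delta(D)e^{X(D)-X(D')})^{1/2}$.

(c) If $D^c\subset B(0,r)$ and $|x|\ge10r\ge10$, then $\operatorname{CR}(D)=|x|^2\operatorname{cap}(D^c)^{-1}(1+O(r/|x|))$, where cap is logarithmic capacity.

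*Proof.* By the Beurling and Koebe estimates, a connected subset $E$ of a simply connected planar domain $\Omega\ni x$ has conformal diameter at most $C(\operatorname{diam}E/\operatorname{dist}(x,\partial\Omega))^{1/2}$. Together with Koebe's theorem this gives (a) for finite $D$. Applied to $\varphi_D^{-1}(D')$, it gives (b).

If $D^c$ is finite, apply $m(\zeta)=1/(\zeta-y)$ with $y\in D^c$. Taking $y$ nearest to $x$ gives $\operatorname{CR}\asymp R\min_{k\in D^c}|x-k|/|k-y|$. This minimum lies between $\max(1/2,R/\ell)$ and $1+2R/\ell$.

For the mesh we may assume $\ell\ge10$. Given a face $h$, take $y$ at distance at least $\ell/3$ from $h$. Then $\operatorname{diam}m(h)\le C\ell^{-2}$ and $\operatorname{dist}(m(x),m(D^c))\ge R/((R+\ell)\ell)$, which proves (a).

For (c), use the conformal map $g$ from $D$ onto $\{|\zeta|>\operatorname{cap}D^c\}$ with $g(\zeta)\sim\zeta$ at infinity. It satisfies $g(x)=x+O(r)$ and $g'(x)=1+O(r^2/|x|^2)$. ∎

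Define $N(D)=d(x,D^c)$ and $u_z(D)=Ez^{N(D)}$. The *layer* $D_k$ is the component of $x$ in $\{f\in D:d(f,D^c)\ge k\}$, or $\varnothing$ if there is none. Thus $N(D)=\#\{k\ge1:D_k\neq\varnothing\}$.

**Lemma 2.2.**

(a) Almost surely each nonempty $D_k$ is a domain, and $D_{k+1}=(D_k)_1$. Given $D_1,\dots,D_k$, the colours in $D_k$ are independent and fair.

(b) If $x\in U\subset D$ are domains and $m=d(U,D^c)$, then $U_k\subset D_{m+k}$ for $k\ge0$.

(c) Let $\Gamma$ be a blue circuit around $x$ which, together with its inside, lies in $D$. Let $U$ be the component of $x$ in $\Gamma^c$, and let $m=d(\Gamma,D^c)$. Then $U\subset D_m$, and $D_{m+k}=U_k$ for $k\ge1$.

*Proof.* The set $D^c\cup\{d(\cdot,D^c)=0\}$ is connected, and it is a.s. finite if $D^c$ is. So $D_1$ is a domain or is empty.

For a domain $U\ni x$, we have $D_1=U$ exactly when every outer neighbour of $U$ is a yellow face of $D$ joined to $D^c$ through blue faces outside $U$ (possibly none). This event depends only on colours outside $U$. On it, $d(f,D^c)=1+d(f,U^c)$ for $f\in U$. This proves (a).

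For $f\in U$ we have $d(f,D^c)\ge d(f,U^c)+m$ in case (b), with equality in case (c). In case (c) we also have $d(\cdot,D^c)=m$ on $\Gamma$. ∎

We shall prove that, uniformly in finite domains $D$ and in $z\in V$,
$$u_z(D)=A_1(z)\operatorname{CR}(D)^{\Lambda(z)}\big(1+O(\operatorname{CR}(D)^{-c})\big), \tag{2.1}$$
$$Ez^{d(0,x)}=A_2(z)|x|^{2\Lambda(z)}\big(1+O(|x|^{-c})\big). \tag{2.2}$$

These imply Theorem 1. Indeed, $T(0,x)=t(0)+t(x)+d(0,x)$, and the passage time from $0$ to $\partial D$ is $t(0)+N(D)$. In both sums the terms are independent. Also $b_{0,n}=t(0)+d(0,H^c)$, where $H=\{\operatorname{Re}v<n+1\}$ has conformal radius $2n+O(1)$. Estimates for finite domains pass to $H$ by exhaustion.

We will use the following *dyadic argument*. Suppose a positive quantity equals $\kappa_R(1+O(R^{-c}))$ for all objects of size in $[R,4R]$. The windows for $R$ and $2R$ overlap, so $\kappa_{2^j}$ converges geometrically to some $A>0$. The quantity therefore equals $A(1+O(\text{size}^{-c}))$.

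**Convention for Sections 3 and 4.** If $D^c$ is finite, merge all faces outside a very large ball into a single face $h_\infty\ni\infty$ with one fair colour. As the ball grows, the conformal diameter of $h_\infty$ tends to $0$, and the law of $D_1$ converges in total variation. So it suffices to treat domains with finitely many faces, one of which may be $h_\infty$. Lemma 2.1(b) remains valid.

## 3. Cardy's formula with a uniform rate

The first lemma is a form of the extremal length argument in [KeS].

**Lemma 3.1.** There is $c_0>0$ with the following property. For $\zeta\in\overline{\mathbb D}$ and $\delta(D)\le s\le s'$, the probability that a monochromatic path in $D$ goes from conformal distance at most $s$ to conformal distance at least $s'$ from $\varphi_D(\zeta)$ is at most $C(s/s')^{c_0}$.

*Proof.* Fix a large $K$ and consider the annuli about $\zeta$ with radii $a$ and $Ka$, where $a=K^{2j}s$. They meet disjoint sets of faces, so at most one meets $h_\infty$. It suffices to show that each of the others is crossed with probability at most $1/2$.

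Consider the images under $\varphi_D$ of the arcs $\{|\cdot-\zeta|=\rho\}\cap\mathbb D$ with $a<\rho<Ka$. Let $l$ be the infimum of their Euclidean lengths. A crossing contains a curve meeting all of them; let $\Delta$ be its Euclidean diameter.

Each image arc has length at least $l$ inside the disc of radius $\Delta+l$ about a fixed point of the curve. The length–area inequality gives
$$l^2\,\frac{\log K}{2\pi}\le\pi(\Delta+l)^2 .$$
The curve also meets at least $K-1$ hexagons, so $\Delta\ge c\sqrt K$. Hence $\Delta/(l+1)\to\infty$ uniformly as $K\to\infty$. The curve meets a deterministic arc of length at most $l+1$, so RSW gives the claim. ∎

Let $\tau=e^{2\pi i/3}$ and $w<y_1<y_2<y_3<w+2\pi$. Let $\Phi$ map $\mathbb D$ conformally onto the triangle with vertices $\Phi(e^{iy_j})=\tau^j$. Set
$$\Pi(w,y_1,y_2,y_3)=|\Phi(e^{iw})-\tau|/\sqrt3 .$$

**Proposition 3.2.** There is $c_1\in(0,1]$ with the following property. Let $a,b_1,b_2,b_3$ be boundary vertices of $D$ with angles $w,y_1,y_2,y_3$, all four gaps being at least $1/10$. Then a blue path in $D$ joins the arcs $(ab_1)$ and $(b_2b_3)$ with probability $\Pi+O(\delta(D)^{c_1})$.

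*Proof.* We may assume that $\delta=\delta(D)$ is small. Steps 1 and 2 follow [KhS].

*Step 1: the observable.* Replace the four vertices by the midpoints $p_0,u_1,u_2,u_3$ of the end edges of the two arcs. The event is unchanged, and the angles move by $O(\delta)$.

For a vertex or midpoint $p\notin\{u_j\}$, let $W(p)$ be the family of sets of half-edges of $\overline D$ whose points of odd degree are exactly $u_1,u_2,u_3,p$. It has $2^{|D|}$ elements. If $p$ is a midpoint, each element consists of loops and two disjoint paths pairing the four points. Let $F(p)$ be the average of $\tau^j$ over $W(p)$, where $u_j$ is the partner of $p$. Set $F(u_j)=\tau^j$.

For $p\in\partial D$, the elements of $W(p)$ are the interfaces of the colourings of $D$, with outside colours alternating at the four points. Hence $F$ maps the arc $(u_ju_{j+1})$ into the side $[\tau^j,\tau^{j+1}]$, and the crossing probability is $|F(p_0)-\tau|/\sqrt3$.

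Let $p_1,p_2,p_3$ be the midpoints around an interior vertex $v\notin h_\infty$, in counterclockwise order. The map $\xi\mapsto\xi\oplus[v,p_k]$ is a bijection $W(v)\to W(p_k)$. The partner of $p_k$ does not depend on $k$ unless $\xi$ contains a *tripod*, that is, three disjoint paths from $v$ to $u_1,u_2,u_3$. In that case the partner is $u_{k+j}$ for some fixed $j$. Since $\sum\tau^k=\sum\tau^{2k}=0$,
$$\sum_k(p_k-v)F(p_k)=0. \tag{3.1}$$

*Step 2: continuity.* Let $s\ge\delta$ be small. If $v$ is at conformal distance at least $s/2$ from $\partial D$, then
$$|F(p_k)-F(p_{k'})|\le C(\delta/s)^{c_0}. \tag{3.2}$$
To see this, take $\xi$ with a tripod, and let $\gamma$ be its leg from $u_1$. Add modulo 2 a path from $v$ to $u_3$ that uses no half-edge of $\gamma$ and is chosen as a function of $\gamma$ alone. The result has odd points $u_1,u_2$, and its path from $u_1$ begins with $\gamma$. So this map is injective. Its images correspond to colourings with an interface from $u_1$ to $u_2$ through $v$, and Lemma 3.1 gives (3.2).

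Next, let $p'$ be a boundary midpoint at conformal distance at least $\sqrt s$ from the $u_j$. If $p$ is within conformal distance $10s$ of $p'$, then
$$|F(p)-F(p')|\le Cs^{c_0/2}. \tag{3.3}$$
Indeed, adding a fixed path from $p'$ to $p$ of conformal diameter $O(s)$ is a bijection $W(p')\to W(p)$. It preserves the partner unless the interface joining two of the $u_j$ meets the added path. That interface bounds the cluster of an arc $(u_ju_{j+1})$ not containing $p'$. So a monochromatic path joins this arc to the $O(s)$-neighbourhood of $p'$, and Lemma 3.1 applies.

*Step 3: approximate holomorphicity.* For $\zeta\in\mathbb D$, let $G(\zeta)$ be the value of $F$ at an edge midpoint of a face containing $\varphi_D(\zeta)$. For $|\zeta|=1$, use the midpoint of a boundary edge containing $\varphi_D(\zeta)$. Take $s=\delta^b$, with $b>0$ so small that $(\delta/s)^{c_0}/s+\delta/s^2\le s$.

Let $\Psi$ be smooth, with $|\nabla^j\Psi|\le Cs^{-j}$ for $j\le2$. Suppose it is supported at distance at least $s$ from $\partial\mathbb D$, and from $\zeta_\infty=\varphi_D^{-1}(\infty)$ if that point exists. We claim that
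$$\int_{\mathbb D}G\,\bar\partial\Psi=O(s). \tag{3.4}$$

Put $\psi=\varphi_D^{-1}$ and $\tilde\Psi=(\Psi\circ\psi)\psi'$, so that $\bar\partial\tilde\Psi=(\bar\partial\Psi\circ\psi)|\psi'|^2$. Near the support, Koebe's distortion theorem gives $|\psi'|\le C\delta$ and $|\nabla^j\tilde\Psi|\le C|\psi'|^{j+1}s^{-j}$. The sum of $|\psi'|^2$ over the vertices there is $O(1)$.

Multiply (3.1) by $\tilde\Psi(v)$, sum over $v$, and regroup by edges. View each edge $e$ as a complex number, and let $p_e$ be its midpoint. Taylor's formula gives
$$\sum_eF(p_e)\big(e^2\,\partial\tilde\Psi(p_e)+|e|^2\,\bar\partial\tilde\Psi(p_e)\big)=O(\delta/s^2).$$
Group the edges in threes by their endpoint in one class of the bipartite hexagonal lattice. In each group $\sum e^2=0$. By (3.2), the terms with $e^2$ therefore sum to $O(s)$. Again by (3.2), the remaining terms sum to a fixed nonzero multiple of $\int G\bar\partial\Psi$, up to $O(s)$. This proves (3.4).

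*Step 4: the boundary problem.* The function $1/\Phi'(\zeta)$ equals $\prod_j(1-\zeta e^{-iy_j})^{2/3}$ times a constant of order one. On the unit circle define
$$q(\zeta)=\frac{G(\zeta)-\Phi(\zeta)}{i\zeta\Phi'(\zeta)} .$$
This function is **real**, because its numerator and denominator are parallel to the same side of the triangle. It is $O(|\zeta-e^{iy_j}|^{2/3})$ near each marked point. Together with (3.3), this gives
$$|q(\zeta)-q(\zeta')|\le C(|\zeta-\zeta'|+\delta)^c. \tag{3.5}$$

For $0\le k\le s^{-1/2}$, apply (3.4) to $\Psi=\eta(|\zeta|)\,\eta_\infty(\zeta)\,\zeta^k/\Phi'(\zeta)$. Here $\eta$ decreases from $1$ to $0$ on $[1-2s,1-s]$. The cutoff $\eta_\infty$ vanishes within distance $s$ of $\zeta_\infty$ and equals $1$ beyond distance $2s$; it changes the integral by $O(s)$.

What remains is an average of contour integrals of $G\zeta^k/\Phi'$ over circles of radius $1-O(s)$. By (3.3), we may move these to the unit circle at cost $O(s^c)$. Since $\oint\Phi\zeta^k/\Phi'\,d\zeta=0$, we obtain
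$$\int_0^{2\pi}q(e^{iy})e^{i(k+2)y}\,dy=O(\delta^c).$$
As $q$ is real, its Fourier coefficients of order $2\le|m|\le s^{-1/2}$ are all $O(\delta^c)$.

Take the Fejér mean of $q$ of order $\delta^{-c'}$, with $c'$ small. By (3.5), it follows that $q$ is uniformly within $O(\delta^{c''})$ of a trigonometric polynomial of degree one. This polynomial is $O(\delta^{c''})$ at the three separated marked points, hence everywhere. So $q=O(\delta^{c''})$. Evaluating at $p_0$ finishes the proof. ∎

## 4. The law of one layer

Let $Z(D)=X(D)-X(D_1)$, with $Z(D)=\infty$ if $D_1=\varnothing$.

**Theorem 4.1.** For every domain $D$,
$$\sup_t|P(Z(D)<t)-P(S<t)|\le C\delta(D)^c .$$

*Proof.* We may assume that $\delta_0=\delta(D)$ is small.

*Step 1: exploration.* Start with $\Omega_0=D$ and a boundary vertex $a_0$. Given $(\Omega_n,a_n)$, reveal the face $h$ of $\Omega_n$ containing the boundary edge that starts at $a_n$ in the counterclockwise direction. Stop if $h=x$.

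Otherwise let $\Omega_{n+1}$ be the component of $x$ in $\Omega_n\setminus h$. Its boundary consists of one crosscut $I\subset\partial h$ and one arc $J\subset\partial\Omega_n$. Orient this boundary counterclockwise. Let $a_{n+1}$ be the first point of $I$ if $h$ is blue, and the last point of $I$ if $h$ is yellow.

Colour $\partial D$ blue, and give each $I$ the colour of its face $h$. As long as a blue edge remains, $\partial\Omega_n$ consists of a blue arc starting at $a_n$ and a possibly empty yellow arc ending at $a_n$. During this period every revealed face has $d(h,D^c)=0$, so $D_1\subset\Omega_n$. When no blue edge remains, $\Omega_n$ is surrounded by yellow faces, so $\Omega_n=D_1$. The process $(\Omega_n,a_n)$ can be continued past that time.

Put $t_n=X(D)-X(\Omega_n)$ and $T=\frac12\log(1/\delta_0)$. While $t_n\le T+1$, the mesh of $\Omega_n$ is at most $\delta:=C\delta_0^{1/4}$, by Lemma 2.1(b). In particular, $x$ does not touch the boundary and is not revealed.

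*Step 2: one step in conformal coordinates.* Let $w_n$ be the angle of $a_n$ in $\Omega_n$, and let $f=\varphi_{\Omega_n}^{-1}\circ\varphi_{\Omega_{n+1}}$. The set $\mathbb D\setminus f(\mathbb D)$ lies within distance $\delta$ of $e^{iw_n}$. By comparison of harmonic measures, the angles of $I$ in $\Omega_{n+1}$ form an interval $[\alpha_-,\alpha_+]$ of length $O(\delta)$.

On the circle, $-\log|f|$ vanishes off this interval and is $O(\delta)$ on it. The Schwarz formula gives
$$\log\frac{f(\zeta)}\zeta=-\int\frac{e^{i\alpha}+\zeta}{e^{i\alpha}-\zeta}\,\mu_n(d\alpha),$$
where $\mu_n$ is a positive measure on $[\alpha_-,\alpha_+]$ of mass $t_{n+1}-t_n=O(\delta^2)$. So a point of $J$ with new angle $y\in[\alpha_+,\alpha_-+2\pi]$ has old angle
$$g(y)=y-\int\cot\frac{y-\alpha}2\,\mu_n(d\alpha). \tag{4.1}$$

The old angles of $\partial\Omega_n\setminus J$ thus form the interval
$$[\alpha_-',\alpha_+']=[g(\alpha_-+2\pi)-2\pi,\ g(\alpha_+)]\subset[\alpha_-,\alpha_+].$$
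Choose the real lifts so that $w_n\in[\alpha_-',\alpha_+']$ and $w_{n+1}\in\{\alpha_-,\alpha_+\}$. Then $|w_{n+1}-w_n|\le C\delta$. Since $g(y)-y$ is monotone, also $|g(y)-y|\le C\delta$.

*Step 3: two moment estimates.* Put $\varepsilon=\delta^{c_1/3}$. Starting from a stopping time $m$ with $t_m\le T$, run until $t_n-t_m\ge\varepsilon^2$ or $|w_n-w_m|\ge\varepsilon$. Call this a *block*. Its increments satisfy $\Delta t\le2\varepsilon^2$ and $|\Delta w|\le2\varepsilon$. We claim that, conditionally on the past,
$$E\Delta w=O(\varepsilon^3),\qquad E[(\Delta w)^2-6\Delta t]=O(\varepsilon^3). \tag{4.2}$$

Choose boundary vertices $b_j$ of $\Omega_m$ whose relative angles $y_j-w_m$ are within $O(\delta)$ of either $(\frac\pi2,\pi,\frac{3\pi}2)$ or $(\frac\pi3,\frac\pi2,\pi)$. Put $k_j=\cot\frac{y_j-w_m}2$. By (4.1) and induction, the $b_j$ stay on the boundary during the block, and $\Delta y_j=k_j\Delta t+O(\varepsilon^3)$.

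During the block, a blue crossing from $(a_nb_1)$ to $(b_2b_3)$ exists in $\Omega_n$ if and only if one from $(a_{n+1}b_1)$ exists in $\Omega_{n+1}$. Indeed, a path from $(b_2b_3)$ can leave $\Omega_{n+1}$ only through $h$, and $h$ touches $(a_nb_1)$. So Proposition 3.2 gives $E\Delta\Pi=O(\varepsilon^3)$.

Write $\Sigma=k_1+k_2+k_3$. We have
$$3\,\partial_w^2\Pi=\Sigma\,\partial_w\Pi,\qquad \sum_jk_j\,\partial_{y_j}\Pi=-\Sigma\,\partial_w\Pi .$$
The first identity holds because $\partial_w\Pi$, as a function of $w$, is a nonzero multiple of $\prod_j(\sin\frac{y_j-w}2)^{-2/3}$. For the second, note that $\Pi$ is a function of the logarithmic cross-ratio
$$\Xi=\log\frac{\sin\frac{y_1-w}2\,\sin\frac{y_3-y_2}2}{\sin\frac{y_2-w}2\,\sin\frac{y_3-y_1}2},$$
which satisfies $2\partial_w\Xi=k_2-k_1$ and $2\sum_jk_j\partial_{y_j}\Xi=(k_1-k_2)\Sigma$.

Taylor's formula now gives
$$E\Delta w+\tfrac\Sigma6\,E[(\Delta w)^2-6\Delta t]=O(\varepsilon^3).$$
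The two choices of the $b_j$ give $\Sigma$ close to $0$ and to $1+\sqrt3$. This proves (4.2).

*Step 4: Brownian approximation.* Run successive blocks until $t_n>T$. Since $\Delta t+(\Delta w)^2\ge\varepsilon^2$, (4.2) gives $E\Delta t\ge\varepsilon^2/8$. So the expected number of blocks is $O(T\varepsilon^{-2})$.

Let $M_k$ be the martingale obtained by summing the conditionally centred increments $\Delta w$. By Skorokhod embedding, $M_k=\sqrt6\,\beta(s_k)$ for a Brownian motion $\beta$. (At each stage, embed the increment and then sample the rest of the block conditionally on it.) Given the past, $E\Delta s=E\Delta t+O(\varepsilon^3)$ and $E(\Delta s)^2=O(\varepsilon^4)$.

Let $m_k$ be the end of the $k$-th block. Summing the drifts and applying Doob's inequality gives
$$E\max_k|s_k-t_{m_k}|+E\max_k|w_{m_k}-w_0-M_k|\le C\varepsilon T .$$
Put $\rho=\varepsilon^{1/5}$. Apply Markov's inequality at level $\varepsilon^{1/2}$, and use the modulus of continuity of $\beta$. Outside an event of probability $O(\delta_0^c)$,
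$$|w_n-w_0-\sqrt6\,\beta(t_n)|\le\rho\quad\text{whenever }t_n\le T, \tag{4.3}$$
and $\sqrt6\beta$ oscillates by at most $\rho/10$ on each corresponding interval $[t_n,t_{n+1}]$.

Let $\Theta$ solve (1.1) with this $\beta$, enlarging the probability space if necessary. Its drift is at most $2/\delta$ when $\Theta\ge\delta$, and at least $-2/\delta$ when $\Theta\le2\pi-\delta$. Since $t_{n+1}-t_n=O(\delta^2)$, it oscillates by at most $\rho/2$ on each of these intervals. We may also assume $S<T-1$, at a further cost $O(\delta_0^c)$.

*Step 5: the yellow arc.* Let $[o_n,w_n]$ be the angles of the yellow arc, and put $\theta_n=w_n-o_n$. Let $n_*$ be the first $n$ with $\theta_n\ge2\pi-10\rho$. For $n<n_*$,
$$o_n-o_{n+1}\ \ge\ \int\cot\frac{\alpha-o_{n+1}}2\,\mu_n(d\alpha),\qquad\text{with equality if }\theta_n>C\delta. \tag{4.4}$$
Indeed, if $o_n<\alpha_-'$, the endpoint lies in $J$ and (4.1) gives equality. Otherwise $o_{n+1}=\alpha_-$, and the integral equals $\alpha_-'-\alpha_-\le o_n-o_{n+1}$. In both cases $|o_{n+1}-o_n|\le C\delta$, and $\alpha-o_{n+1}=\theta_n+O(\delta)$ on the support of $\mu_n$.

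Set
$$e_n=o_0-o_n-\int_0^{t_n}\cot(\Theta_t/2)\,dt .$$
Then $|\theta_n-\Theta(t_n)-e_n|\le\rho$ by (4.3), and $|e_{n+1}-e_n|\le\rho$.

If $e_n>3\rho$, then $\theta_n>\Theta_t+\rho$ throughout $[t_n,t_{n+1}]$. Equality holds in (4.4), and $\cot$ is decreasing, so $e_{n+1}\le e_n$. If $e_n<-3\rho$, the inequality in (4.4) gives $e_{n+1}\ge e_n$ in the same way. Hence $|e_n|\le4\rho$, and
$$|\theta_n-\Theta(t_n)|\le5\rho\qquad(n\le n_*,\ t_n\le T).$$
Consequently $S'\le t_{n_*}\le S$, where $S'$ is the hitting time of $2\pi-15\rho$ by $\Theta$.

*Step 6: closing the circuit.* Since $\cot(y/2)\le2/y$, comparison of $2\pi-\Theta$ with a multiple of a Bessel process of dimension $5/3$ gives $P(S-S'>\rho)\le C\rho^{1/6}$.

The blue arc of $\Omega_{n_*}$ has angular length at most $10\rho$. Each face revealed afterwards, while a blue edge remains, touches this arc or a blue path in $\Omega_{n_*}$ starting from it. By Lemma 3.1, with conditional probability $1-O(\rho^c)$ all these faces lie within conformal distance $2\sqrt\rho$ of $a_{n_*}$. In that case
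$$\varphi_{\Omega_{n_*}}\big((1-2\sqrt\rho)\mathbb D\big)\subset D_1\subset\Omega_{n_*}.$$
Altogether, $P(|Z(D)-S|>C\sqrt\rho)\le C\delta_0^c$. Since $S$ has a bounded density, the theorem follows. ∎

## 5. Proof of (2.1) and (2.2) for $0\le z\le1$

All estimates in this section are uniform in $z\in[0,1]$. Let $N_r(D)$ be the number of nonempty layers $D_k$, $k\ge1$, with $\operatorname{CR}(D_k)>r$.

**Lemma 5.1.** There is a positive continuous function $a$ on $[0,1]$ such that, if $t=X(D)-\log r\ge1$,
$$Ez^{N_r(D)}=a(z)e^{\Lambda(z)t}+O\big(e^{-t}+(\delta(D)e^{2t})^c\big).$$

*Proof.* We may assume that $\delta(D)e^{2t}$ is small. Let $S_k$ be a sum of $k$ independent copies of $S$. For all subdomains with $\operatorname{CR}>r$, the error in Theorem 4.1 is at most $\varepsilon=C(\delta(D)e^t)^c$, by Lemma 2.1(b). Induction and the Markov property give
$$|P(N_r\ge k)-P(S_k<t)|\le k\varepsilon .$$
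Both probabilities decrease in $k$, and $P(S_k<t)\le e^t\chi(1)^{-k}$. So the difference is $O((t+\log\frac1\varepsilon)\varepsilon)$ uniformly in $k$. Within the stated error, $Ez^{N_r}$ therefore equals
$$1-(1-z)\sum_{k\ge1}z^{k-1}P(S_k<t).$$

By (1.2), the Laplace transform of this function of $t$ is
$$\frac1\lambda-\frac{1-z}{\lambda(\chi(\lambda)-z)}.$$
The zeros of $\chi-z$ are $\frac1{12}-\frac34\big(2j\pm\frac1\pi\arccos\frac z2\big)^2$, $j\in\mathbb Z$. Apart from the simple zero $\Lambda(z)$, they all lie below $-3/2$. In vertical strips, $|\chi|$ grows like $\exp(c|\operatorname{Im}\lambda|^{1/2})$.

For $z<1$, invert the second term and move the contour to $\operatorname{Re}\lambda=-1$. The residue at $0$ cancels the constant $1$. The residue at $\Lambda(z)$ gives $a(z)=(z-1)\Lambda'(z)/\Lambda(z)$, which extends continuously with $a(1)=1$. The remaining integral is $O(e^{-t})$. ∎

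**Lemma 5.2.** Let $10\le r\le R/4$. Let $\mathcal U$ be a family of domains containing $x$, closed under enlargement, with $B(x,r)\in\mathcal U$. Put $N_{\mathcal U}(D)=\#\{k\ge1:D_k\in\mathcal U\}$. There is $\kappa=\kappa(z,\mathcal U,R)>0$ such that for every domain $D\supset B(x,3R)$,
$$Ez^{N(D)}=\kappa\,Ez^{N_{\mathcal U}(D)}\big(1+O((r/R)^c)\big).$$

*Proof.* Let $B=B(x,R)$. Let $\mu_{\mathcal U}$ be the percolation measure reweighted by $z^{N_{\mathcal U}(B)}$. This weight is increasing in the set of blue faces. Put $Y_{\mathcal U}=z^{N_{\mathcal U}(D)-N_{\mathcal U}(B)}$, so that
$$\mu_{\mathcal U}[Y_{\mathcal U}]=Ez^{N_{\mathcal U}(D)}/Ez^{N_{\mathcal U}(B)} .$$

By Lemma 2.2(b), $Y_{\mathcal U}\le H:=z^{d(B,D^c)}$. The variable $H$ is increasing and depends only on colours outside $B$. By Lemma 2.2(c), $Y_{\mathcal U}=H$ if the annuli about $x$ with radii $(R/2,R)$ and $(R,2R)$ contain blue circuits joined by a blue path. So FKG and RSW give
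$$\mu_{\mathcal U}[Y_{\mathcal U}]\ge c\,EH. \tag{5.1}$$

Under $\mu_{\mathcal U}$, given any revealed colours, the next face is blue with probability at least $1/2$. Take two families $\mathcal U,\mathcal U'$. Using common uniform variables, sample face by face an unweighted configuration $\omega$ and configurations with laws $\mu_{\mathcal U}$ and $\mu_{\mathcal U'}$. A face that is blue in $\omega$ is then blue in all three. Outside $B$, use the same independent colours in all three.

Explore outwards to find the innermost blue circuit $\Gamma$ of $\omega$ that surrounds $B(x,r)$ in $B$, revealing only the faces on and inside $\Gamma$. This fails with probability $O((r/R)^c)$, independently of $H$.

On success, Lemma 2.2(c) shows that both weighted configurations have the same conditional law outside $\Gamma$, with weight $z^{d(\Gamma,B^c)}$. Make them equal there. Then $Y_{\mathcal U}=Y_{\mathcal U'}=z^{d(\Gamma,D^c)-d(\Gamma,B^c)}$. Hence
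$$|\mu_{\mathcal U}[Y_{\mathcal U}]-\mu_{\mathcal U'}[Y_{\mathcal U'}]|\le C(r/R)^c\,EH .$$
Take $\mathcal U'$ to be the family of all domains containing $x$, and use (5.1). ∎

Now let $r=R^{1-b}$, with $b>0$ a small constant, and let $D$ be finite with $4R\le R(D)\le16R$. Apply Lemma 5.2 to $\mathcal U=\{\operatorname{CR}>r\}$, which contains $B(x,2r)$. Then apply Lemma 5.1, with $\delta(D)\le CR^{-1/2}$ and $e^t\asymp R^b$. For small $b$ this gives
$$u_z(D)\operatorname{CR}(D)^{-\Lambda(z)}=\kappa_R(1+O(R^{-c})),$$
with $\kappa_R$ independent of $D$. The dyadic argument proves (2.1).

For (2.2), let $10R\le|x|\le40R$ and $U=B(0,r)$. Apply Lemma 5.2 with marked face $0$, domain $\{x\}^c$, and the family of domains containing $U$. This gives
$$Ez^{d(0,x)}=\kappa_R'\,Ez^{d(U,x)}(1+O(R^{-c})).$$
Next apply Lemmas 5.2 and 5.1, as in the previous paragraph, to the domain $U^c$ with marked face $x$. Its mesh is $O(r^{-1/2})$, and $e^t\asymp R^{2b}$. With Lemma 2.1(c) we obtain
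$$Ez^{d(0,x)}=\kappa_R''\,|x|^{2\Lambda(z)}(1+O(R^{-c})).$$
The dyadic argument proves (2.2).

## 6. Proof of (2.1) and (2.2) for $1\le z\le z_0$

The weight $z^N$ is no longer increasing, so we use a renewal argument.

Call $D$ *regular* if $\ell(D)>4R(D)$. Finite domains are regular, and so are subdomains of regular domains. For regular domains, $\operatorname{CR}\asymp R$.

**Lemma 6.1.** For each $K$ there are $p,K'>0$ with the following property. For all large $y$ there is a measure $m_y$ of mass at least $p$, carried by domains with $X\ge y-K'$, such that $P(D_1\in\cdot)\ge m_y$ for every regular $D$ with $X(D)\in[y-K,y]$.

*Proof.* These domains have $\rho\le R(D)\le K_1\rho$, where $\rho=ce^{y-K}$ and $K_1$ depends only on $K$. Consider the following event in the whole plane, with annuli centred at $x$:

- there is a yellow circuit between radii $\rho/8$ and $\rho/4$;
- there is a blue circuit between radii $1.2^j\rho/2$ and $1.2^{j+1}\rho/2$ for each $j\ge0$ with $1.2^j\le4K_1$;
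- a blue path joins all these blue circuits.

By RSW, FKG and independence, it has probability at least $p(K)>0$.

By regularity, $D^c$ crosses one of the annuli containing a blue circuit. So the first blue circuit $\Gamma$ satisfies $d(\Gamma,D^c)=0$. By Lemma 2.2(c), on this event $D_1$ does not depend on $D$. It also contains the inside of the yellow circuit. ∎

We treat two classes together:

- regular domains, for which we set $L=\infty$;
- domains with marked face $x$ that do not contain $0$, with $|x|$ large, for which we set $L=2\log|x|$.

In the second class, $R\le|x|\le R+\ell$. By Lemma 2.1(a), in both classes $X\le L+C$, and the error in Theorem 4.1 is $O(\varepsilon(X))$, where
$$\varepsilon(X)=e^{-2\gamma X}+e^{-2\gamma(L-X)}$$
for some constant $\gamma\in(0,1)$.

Write $\Lambda=\Lambda(z)\ge0$. Define
$$v(D)=u_z(D)e^{-\Lambda X(D)},\qquad \mathcal Kf(D)=zE\big[e^{-\Lambda Z}f(D_1);\,D_1\ne\varnothing\big].$$
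The Markov property, Theorem 4.1 and (1.2) give
$$v=\mathcal Kv+O(\varepsilon),\qquad v\ge\mathcal Kv,\qquad \mathcal K1=1+O(\varepsilon). \tag{6.1}$$
Fix a large $y_0$, and call $y_0\le X\le L-y_0$ the *bulk*. In the bulk, $\mathcal K$ gives mass at least $c$ to $\{Z\ge1\}$.

*Step 1: bounds on $v$.* The function $\psi(X)=3-e^{-\gamma X}+e^{-\gamma(L-X)}$ is increasing and lies in $[1,C]$. For large $y_0$, in the bulk,
$$\mathcal K\psi\le\psi+C\varepsilon-c\big(\psi(X)-\psi(X-1)\big)\le\psi-\varepsilon .$$
For $X<y_0$ we have $v\asymp1$, since $N$ is bounded. Induction on the graph distance from $x$ to $D^c$ now gives $v\le C\psi$ for $X\le L-y_0$.

If $X>L-y_0$, then $\ell$ is bounded, so the layers leave this range in a bounded number of steps. Hence $v\le C$ throughout.

For regular domains, the same calculation gives $\mathcal K(1+e^{-\gamma X})\ge1+e^{-\gamma X}$ in the bulk. Hence $v\ge c$ on regular domains.

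*Step 2: running down to a level.* In the bulk, let $Q=\mathcal K/\mathcal K1$. This is a Markov kernel satisfying
$$v=Qv+O(\varepsilon),\qquad Q(Z\ge1)\ge c,\qquad Q(Z\ge s)\le Ce^{-cs}+C\varepsilon .$$
In particular, the expected number of visits of $X$ to any unit interval in the bulk is bounded.

For $y_0\le y\le X(D)\le L-y_0$, let $D[y]$ be the first state of the $Q$-chain with $X\le y$. Put $\mathcal E=e^{-2\gamma y}+e^{-2\gamma(L-X(D))}$. Summing over unit intervals gives
$$v(D)=E_Q\,v(D[y])+O(\mathcal E),\qquad Q\big(X(D[y])<y-s\big)\le Ce^{-cs}+C\mathcal E. \tag{6.2}$$

*Step 3: regular domains.* Since $X\ge-1$, the tail in (6.2) is now at most $Ce^{-cs}$. Fix $K$ so that it is at most $1/2$ at $s=K$.

Let $y$ be large and $X(D)\ge y$. Run the chain to $D[y]$, and take one more step if $X(D[y])\ge y-K$. The resulting law $\pi_D$ satisfies
$$v(D)=\pi_Dv+O(e^{-cy}),\qquad \pi_D(X<y-s)\le Ce^{-cs}.$$
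By Lemma 6.1, all these laws dominate a common measure of mass $p_1>0$, with $p_1$ independent of $y$.

Let $\operatorname{osc}(y)$ be the oscillation of $v$ over regular domains with $X\ge y$. It is bounded, by Step 1. Coupling $\pi_D$ and $\pi_{D'}$ gives, for every integer $j_0\ge1$,
$$\operatorname{osc}(y)\le(1-p_1)\operatorname{osc}(y-j_0)+C\sum_{j\ge j_0}e^{-cj}\operatorname{osc}(y-j-1)+Ce^{-cy}.$$
Choose $j_0$ so that $C\sum_{j\ge j_0}e^{-c(j-1)/2}\le p_1/4$. Then choose $0<c'\le c/2$ so that $(1-p_1)e^{c'j_0}\le1-p_1/2$. Induction gives $\operatorname{osc}(y)\le Ce^{-c'y}$. Together with $v\ge c$, this proves (2.1) for all regular domains.

*Step 4: two points.* In the second class, domains with $X\le L/4$ are regular. Applying (6.2) with $y=L/4$ gives
$$v(D)=A_1(z)+O\big(|x|^{-c}+e^{-c(L-X(D))}\big)\qquad(L/4\le X(D)\le L-y_0). \tag{6.3}$$

Take $D=\{0\}^c$ and $R\le|x|\le4R$. Let $b\le1/4$ be small, and put $U=B(0,R^b)$. The first $k$ with $D_k^c\not\subset U$ is $\sigma=1+d(0,U^c)$. With the convention $u_z(\varnothing)=1/z$, the Markov property gives
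$$Ez^{d(0,x)}=E[z^\sigma u_z(D_\sigma)].$$

Let $G$ be the event $\{f:d(0,f)<\sigma\}\subset B(0,\sqrt R)$. A yellow circuit between radii $2R^b$ and $\sqrt R$ implies $G$. So $P(G^c)\le CR^{-c_2}$, with $c_2$ independent of $b$.

Step 1 gives $u_z(D_\sigma)\le C|x|^{2\Lambda}$, and (2.1) at $z^2$ gives $Ez^{2\sigma}\le CR^{b\Lambda(z^2)}$. By Cauchy–Schwarz, $G^c$ contributes $O(|x|^{2\Lambda}R^{-c})$ if $b$ is small.

On $G$, the set $D_\sigma^c$ does not depend on $x$, lies in $B(0,\sqrt R)$, and has capacity at least $cR^b$. Lemma 2.1(c) and (6.3) give
$$|x|^{-2\Lambda}Ez^{d(0,x)}=A_1(z)\,E\big[z^\sigma\operatorname{cap}(D_\sigma^c)^{-\Lambda};G\big]\big(1+O(R^{-c})\big)+O(R^{-c}).$$
The expectation on the right does not depend on $x$.

The left side is at least $c$ by (2.1), because $d(0,x)$ is at least the sum of the independent passage times out of $B(0,|x|/3)$ and $B(x,|x|/3)$. The dyadic argument proves (2.2).

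## 7. Complex $z$ and the corollary

*End of the proof of Theorem 1.* On the $1$-neighbourhood of $[0,z_0]$, the function $f_D(z)=u_z(D)e^{-\Lambda(z)X(D)}$ is holomorphic. It is bounded there by $Ce^{CX(D)}$, since $|u_z|\le u_{z_0+1}$.

If $D,D'$ are finite with comparable conformal radii, Sections 5 and 6 give $|f_D-f_{D'}|\le Ce^{-cX(D)}$ on $[0,z_0]$. The harmonic measure of this segment tends to $1$ as one approaches it. By the two-constants theorem, the same bound holds with $c/2$ on a fixed complex neighbourhood.

Telescoping along balls of radius $2^j$ gives a holomorphic limit $A_1$, with a polynomial rate. After shrinking the neighbourhood, $A_1$ is bounded away from zero. This proves (2.1), and the same argument proves (2.2). ∎

For local estimates we also need a bound away from the positive axis.

**Lemma 7.1.** Fix $r_0,\phi_0>0$. There is $\gamma>0$ such that, for $z=re^{i\phi}$ with $r_0\le r\le z_0$ and $\phi_0\le|\phi|\le\pi$,
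$$|u_z(D)|\le C\operatorname{CR}(D)^{\Lambda(r)-\gamma}\quad(D\text{ regular}),\qquad |Ez^{d(0,x)}|\le C|x|^{2\Lambda(r)-\gamma}.$$

*Proof.* By (2.1) at $z=0$ and RSW gluing, an annulus with radii $1\le\rho<\rho'$ has a blue crossing with probability at most $C(\rho/\rho')^{5/48}$. Set $X(\varnothing)=-1$. For regular $D$ it follows that
$$P(X(D_1)<X(D)-s)\le Ce^{-5s/48}. \tag{7.1}$$

Let $\mathcal P$ be the transition kernel of the layers, restricted to nonempty domains. Put $\lambda=\Lambda(r)-\gamma$, which stays uniformly above $-5/48$ for small $\gamma$, and put $f=e^{\lambda X}$. Theorem 4.1 and the uniform integrability supplied by (7.1) give, as $X\to\infty$,
$$\mathcal P^jf=(\chi(\lambda)^{-j}+o(1))f\qquad(j=1,2).$$
Also by (7.1), the probability of reaching $\varnothing$ within two steps is $o(f)$. Hence
$$u_z=\tfrac12(z\mathcal P+z^2\mathcal P^2)u_z+o(f).$$

Choose $K$ so that $P(Z\le K)\ge1/2$ for large $X$. By Lemma 6.1, both $\mathcal P(D,\cdot)$ and $\mathcal P^2(D,\cdot)$ dominate $m=\frac12m_{X(D)}$. Therefore, as measures,
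$$|z\mathcal P+z^2\mathcal P^2|\le r\mathcal P+r^2\mathcal P^2-(r+r^2-|z+z^2|)\,m .$$
The last coefficient is bounded below, $mf\ge cf(D)$, and $r/\chi(\lambda)=1+O(\gamma)$. So for small $\gamma$ and large $X$,
$$\tfrac12|z\mathcal P+z^2\mathcal P^2|f\le(1-c)f .$$
Induction on the graph distance to $D^c$ gives $|u_z|\le Cf$.

For two points, let $D=\{0\}^c$ and $B=B(x,|x|/10)$. The first $k$ with $B\not\subset D_k$ is $\sigma=1+d(B,0)$. The domain $D_\sigma$ is regular or empty, and $X(D_\sigma)\le\log|x|+C$. By Lemma 2.2(b) it contains the first layer $B_1$ of $B$, which is independent of $\sigma$. Using (7.1),
$$|Ez^{d(0,x)}|\le C\,E[r^\sigma]\,E\big[|x|^\lambda+e^{\lambda X(B_1)}\big]\le C\,E[r^\sigma]\,|x|^\lambda .$$

It remains to show $Er^\sigma\le C|x|^{\Lambda(r)}$. For $r\le1$, use $d(B,0)\ge d(0,B(0,|x|/2)^c)$ and (2.1). For $r\ge1$, use $d(0,x)\ge d(B,0)+N(B)$, independence, (2.1) and (2.2). ∎

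*Proof of Corollary 2.* For complex $s$ near $0$, Theorem 1 gives
$$\log Ee^{sY}=L\Lambda(e^s)+\log A(e^s)+O(e^{-cL}).$$
Cauchy's estimates give part 1. Direct differentiation recovers the values of $\lambda_1$ and $\lambda_2$ stated in the introduction.

For real $|\xi|\le c\sqrt L$, the characteristic function of the normalised variable in part 2 is therefore
$$\exp\big(-\xi^2/2+O((|\xi|+|\xi|^3)/\sqrt L)\big).$$
Esseen's smoothing inequality gives part 2. This is Hwang's quasi-powers argument [Hw].

For part 3, note that $s\mapsto\Lambda(e^s)$ is the inverse of $\lambda\mapsto-\log Ee^{-\lambda S}$. It therefore has positive first and second derivatives. Also $\Lambda'(0)=3/(8\pi)$, and $r\Lambda'(r)\to\infty$ as $r\to\infty$. So the saddle point $r>0$ is unique, and $r\asymp k/L$. Choose $z_0$ large enough to cover all $k\le KL$, and write
$$P(Y=k)=\frac{r^{-k}}{2\pi}\int_{-\pi}^\pi E\big[(re^{i\phi})^Y\big]e^{-ik\phi}\,d\phi .$$

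The phase $H(\phi)=L(\Lambda(re^{i\phi})-\Lambda(r))-ik\phi$ satisfies $H(0)=H'(0)=0$ and $-H''(0)=Lr(r\Lambda'(r))'\asymp k$. Its third and fourth derivatives are $O(k)$.

If $r\le r_0$ with $r_0$ small, the whole circle lies in $V$. The power series of $\Lambda$ then gives $\operatorname{Re}H\le-ck\phi^2$ on $[-\pi,\pi]$. If $r\ge r_0$, the arc $|\phi|\le\phi_0$ lies in $V$ and the same bound holds on it, for small $\phi_0$. By Lemma 7.1, the rest of the circle contributes a relative error $O(e^{-cL})$. In both cases Laplace's method gives part 3.

For part 4 with $k=0$, put $z=0$ in Theorem 1. For fixed $k\ge1$, apply Cauchy's formula on $|z|=1/L$. ∎
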